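# Conjugate gradients in floating point: Chebyshev convergence and backward stability at the sharp precision threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We analyze the unmodified Hestenes–Stiefel conjugate gradient method (CG) with unit roundoff $u$ and condition number $\kappa$. Up to a factor depending on the dimension, if $u\kappa\log(1/\tau)$ is small, the updated residual is reduced by a factor $\tau$ within the exact-arithmetic Chebyshev bound of about $\frac12\sqrt\kappa\log(2/\tau)$ steps. A $3\times3$ example shows that this condition is necessary in the standard rounding model. More generally, the computed convergence curve is that of exact CG on a matrix whose eigenvalues have relative distance $O(u\kappa\log(1/\tau))$ from the true ones, with no factor depending on the number of steps. The analysis covers inexactly applied preconditioners. It proves backward stability, with explicit iteration counts, for CG and for preconditioned CG with iterative refinement. It also gives the optimal cluster width in Greenbaum's theorem for perturbed Lanczos recurrences.

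## 1. Setting and results

### 1.1 The algorithm

Let $A,M\in\mathbb R^{n\times n}$ be symmetric positive definite, $b\ne0$, and $x=A^{-1}b$. Let $\mu=\lambda_1\le\dots\le\lambda_n=L$ be the eigenvalues of $M^{-1}A$, and put $\kappa=L/\mu$. We write $\|\cdot\|$ for the 2-norm, $\|y\|_B^2=y^TBy$, and $\kappa(B)=\|B\|\|B^{-1}\|$.

Preconditioned CG (PCG) starts from $x_0=0$, $r_0=b$ and computes, with $p_0=z_0$,

$$
\begin{aligned}
&z_j=M^{-1}r_j,\qquad \rho_j=r_j^Tz_j,\qquad p_j=z_j+(\rho_j/\rho_{j-1})p_{j-1},\\
&w_j=Ap_j,\qquad \alpha_j=\rho_j/(p_j^Tw_j),\\
&x_{j+1}=x_j+\alpha_jp_j,\qquad r_{j+1}=r_j-\alpha_jw_j .
\end{aligned}\tag{1}
$$

From now on these symbols denote *computed* quantities.

We use the standard model: each operation has relative error at most $u\le1/4$, with no overflow or underflow. Choose $\varepsilon_0\ge u$ such that

$$
|\mathrm{fl}(y^Tz)-y^Tz|\le\varepsilon_0\|y\|\|z\|,\qquad
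\|\mathrm{fl}(Ay)-Ay\|\le\varepsilon_0\|A\|\|y\|.
$$

The usual bounds give $\varepsilon_0=O(n^{3/2}u)$ when $nu\le1/2$.

The preconditioner may be applied by any procedure satisfying

$$
\|z_j-M^{-1}r_j\|_M\le\delta\|r_j\|_{M^{-1}}.
$$

For example, triangular solves with a Cholesky factor of $M$ in precision $u_p$ give $\delta=O(n^{3/2}u_p\kappa(M)^{1/2})$ when this quantity is small. Plain CG has $M=I$ and $\delta=0$.

Put

$$
\varepsilon=\varepsilon_0\kappa(M),\qquad E_j=\|r_j\|_{A^{-1}}^2,\qquad
\Sigma(t)=\bigcup_i[(1-t)\lambda_i,(1+t)\lambda_i].
$$

Below, $C$ and the constants in $\lesssim$ and $O(\cdot)$ are absolute. In each statement, $c_*>0$ is a sufficiently small absolute constant.

### 1.2 Previous results

**Attainable accuracy.** Greenbaum [7] bounded the gap between $r_j$ and $b-Ax_j$. This gives accuracy *provided* $r_j$ becomes small. When the updated residual does so is Problem 2.15 of the Simons workshop list [1].

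Bake, Carson and Ma [2] proved that some iterate has residual

$$
O(nk_\star^2u)\,\kappa(M)^{1/2}\|A\|\max_j(\|x_j\|,\|x\|).
$$

They do not bound the index $k_\star$, and their hypothesis requires, among other things, that $nk_\star u\kappa(A)$ be small. Sinha [18] proved decay of the updated residual for steepest descent when $\varepsilon_0\kappa^2$ is small. Earlier round-off analyses of descent methods and CG variants are due to Woźniakowski [19] and Bollen [3].

Epperly, Greenbaum and Nakatsukasa [5] observed that PCG can require iterative refinement to reach backward stability. Whether refinement suffices is posed as a question in [6].

**Rate of convergence.** Greenbaum [8] showed that perturbed Lanczos and CG recurrences behave like exact ones for a larger matrix with eigenvalues near those of $A$. Her bound on the distance involves a fractional power of $u$.

For $k$ Lanczos steps, Chen [4] obtained distance $\mathrm{poly}(k)\,\varepsilon_0\|A\|$. Knyazev [11, (3.5)] gives the explicit form $O(k^3\eta)$ for local errors of size $\eta$. For the extreme Ritz values alone, Paige [17] has $O(k^{5/2}\varepsilon_0\|A\|)$.

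Such bounds yield the Chebyshev rate for Lanczos-based solvers [14]. With $k\approx\sqrt\kappa$, however, even Paige's bound requires $\varepsilon_0\kappa^{9/4}$ to be small, before any transfer to the recurrence (1). The analyses of inexact preconditioning by Golub and Ye [9] and Notay [15] concern modified recurrences.

### 1.3 New results

**Theorem 1 (exact model).** *Let $0<\tau\le1/2$ and $k\ge1$, and suppose*

$$
\Delta:=k\delta+\varepsilon\kappa\log(1/\tau)\le c_*.
$$

*Run (1) until $k$ steps are done or $E_j\le\tau^2E_0$, and let $K\le k$ be the number of steps taken. Then no breakdown occurs and $E_0>\dots>E_K$.*

*Moreover, there are a diagonal matrix $\tilde A$ with spectrum in $\Sigma(C\Delta)$ and a vector $\tilde b$ whose exact CG residuals satisfy*

$$
\|\tilde r_j\|=\|r_j\|_{M^{-1}},\qquad
\|\tilde r_j\|_{\tilde A^{-1}}^2=(1+O(\Delta))E_j\qquad(0\le j\le K).
$$

*Consequently, for $j\le K$,*

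$$
\sqrt{E_j/E_0}\le(1+C\Delta)\min_{\deg q\le j,\ q(0)=1}\ \max_{\lambda\in\Sigma(C\Delta)}|q(\lambda)|.\tag{2}
$$

**Theorem 2 (Chebyshev rate).** *Let $0<\tau\le1/2$ and suppose $\Delta_\tau:=(\delta\sqrt\kappa+\varepsilon\kappa)\log(1/\tau)\le c_*$. Then $E_j\le\tau^2E_0$ for some*

$$
j\le\Big\lceil(1+C\Delta_\tau)\tfrac12\sqrt\kappa\,\log(2/\tau)\Big\rceil.
$$

**Theorem 3 (stability).** *Put $\ell=\log(1/u)$ and suppose $(\delta\sqrt\kappa+\varepsilon\kappa)\ell\le c_*$. Stop at the first $k$ with $\|r_k\|\le u\|b\|$.*

*(a) This happens with $k\lesssim\sqrt\kappa\,\ell$, and*

$$
\|b-Ax_k\|\lesssim(ku+\varepsilon_0\ell)\,\kappa(M)^{1/2}\|A\|\|x\|,\qquad
\|x-x_k\|_M\lesssim\varepsilon\kappa\ell\,\|x\|_M.
$$

*For plain CG, $(A+F)x_k=b$ for some $F$ with $\|F\|\lesssim(ku+\varepsilon_0\ell)\|A\|$.*

*(b) Suppose also that $\vartheta:=(u\sqrt\kappa+\varepsilon_0)\,\kappa\,\kappa(M)\,\ell\le c_*$. Use this solver in working-precision iterative refinement, starting from zero. After $\lceil2\ell/\log(1/\vartheta)\rceil$ solves, the result $y$ satisfies*

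$$
\|b-Ay\|\lesssim\varepsilon_0\|A\|\|y\|.
$$

**Theorem 4 (sharpness).**

*(a) Let $\kappa>1$, $A=I+\frac{\kappa-1}3\mathbf 1\mathbf 1^T\in\mathbb R^{3\times3}$, $b\perp\mathbf 1$, and $\gamma=u(\kappa-1)/\sqrt3$. The standard model permits rounding errors for which plain CG satisfies*

$$
\sqrt{E_k/E_0}=\|r_k\|/\|b\|\ge\sqrt{1+k^2\gamma^2}\;e^{-\pi/(2\gamma)}\qquad\text{for all }k.
$$

*(b) Let $M=I$ and $0<\delta<1$, and let every eigenvalue of $A$ have even multiplicity. For every $b$, there are preconditioner errors of size $\delta$ for which $E_k\ge e^{-\pi/\delta}E_0$ for all $k$, even in otherwise exact arithmetic. Also, the term $k\delta$ in the width in Theorem 1 has optimal order.*

For $n=3$ and $2\le\kappa\le c_*/u$, Theorems 2 and 4(a) therefore determine the reduction of the updated residual that the standard model guarantees:

$$
\exp\big(-\Theta(1/(u\kappa))\big).
$$

**Theorem 5 (Lanczos).** *Let $A$ be any symmetric matrix. Suppose unit vectors $q_0,\dots,q_k$ and scalars $\alpha_j$, $\beta_0=0$, $\beta_1,\dots,\beta_k>0$ satisfy, for $j<k$,*

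$$
\|Aq_j-\beta_jq_{j-1}-\alpha_jq_j-\beta_{j+1}q_{j+1}\|\le\eta,\qquad
|\beta_{j+1}q_j^Tq_{j+1}|\le\eta.
$$

*Then exact Lanczos produces the same coefficients for a symmetric matrix whose eigenvalues all lie within $Ck\eta$ of the spectrum of $A$. The order $k\eta$ is optimal.*

Floating-point Lanczos satisfies these hypotheses with $\eta\lesssim\varepsilon_0\|A\|$ when $k\varepsilon_0$ is small, after its vectors are rescaled to unit length [16].

**Scope.** The lower bounds concern errors allowed by the stated models, not a particular rounding rule. We do not claim that the dependence on $n$ or $\kappa(M)$, or the product $\delta\sqrt\kappa$, is optimal.

**Method.** A CG step has conserved quantities even when no orthogonality holds (§2). We attach to each state an operator on a larger space (§3). Exact steps change this operator by an orthogonal similarity, and rounding errors change its resolvents slightly. Errors therefore add without being amplified.

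The conservation law was suggested by the integrals of the discrete Neumann system [13]. The enlarged space is related to the lifts of Greenbaum [8] and Chen [4].

## 2. A conservation law

Multiply $r_j,w_j,b$ by $M^{-1/2}$ and $z_j,p_j,x_j,x$ by $M^{1/2}$. Replace $A$ by $M^{-1/2}AM^{-1/2}$. This leaves $E_j,\rho_j,\alpha_j$ unchanged. In the new variables:

- the spectrum of $A$ lies in $[\mu,L]$, and $\|z_j-r_j\|\le\delta\|r_j\|$;
- the inner products and vector updates in (1) have normwise errors $O(\varepsilon)$ relative to their operands;
- $\|w_j-Ap_j\|\le\varepsilon L\|p_j\|$, because the original matrices satisfy $\|A\|\le L\|M\|$.

We use these variables until the proof of Theorem 3.

### 2.1 Exact steps and kicks

A *state* is a pair $(r,s)$ of vectors. Put $\theta=r^Ts$ and $E=r^TA^{-1}r$. An *exact step* maps $(r,s)$ to $(r',s')$, where

$$
s'=s+r/\|r\|^2,\qquad a=1/\|s'\|_A^2,\qquad r'=r-aAs'.\tag{3}
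$$

Iterating from $(b,0)$ is exact CG, with $s'=p/\rho$. Direct expansion gives

$$
\theta'=\theta,\qquad E'=E-(1+2\theta)a,\qquad
\|s'\|^2=\|s\|^2+(1+2\theta)/\|r\|^2.\tag{4}
$$

We use two kinds of perturbation.

- An *$s$-kick* replaces $s$ by $s+d$. Its size is $\|r\|\|d\|$.
- An *$r$-kick* replaces $r$ by $r+g-\gamma As/\|s\|_A^2$. Its size is $\|g\|\|s\|+|\gamma|$.

For the computed run, put $s_{-1}=0$, $s_j=p_j/\rho_j$, and $a_j=1/\|s_j\|_A^2$.

**Lemma 1.** *Suppose $\delta+\varepsilon\kappa$ is sufficiently small and the run reaches $r_j\ne0$. Then $\rho_j>0$ and*

$$
s_j=s_{j-1}+d_j+r_j/\|r_j\|^2,\qquad
\|r_j\|\|d_j\|\lesssim\delta+\varepsilon+\varepsilon\|r_j\|\|s_{j-1}\|.
$$

*If $s_j\ne0$, then $\alpha_j$ is defined, $\alpha_jp_j=(1+\gamma_j)a_js_j$, and $r_{j+1}=r_j-\alpha_jAp_j+g_j$, where*

$$
|\gamma_j|\lesssim\varepsilon La_j\|s_j\|^2\le\varepsilon\kappa,\qquad
\|g_j\|\lesssim\varepsilon(\|r_j\|+La_j\|s_j\|).
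$$

*Proof.* We have $\rho_j=(1+O(\delta+\varepsilon))\|r_j\|^2$. Dividing the computed update of $p_j$ by $\rho_j$ gives $s_j=s_{j-1}+z_j/\rho_j$, with error $O(\varepsilon)(\|s_{j-1}\|+1/\|r_j\|)$. This proves the first claim.

The computed denominator of $\alpha_j$ is $p_j^TAp_j+O(\varepsilon L\|p_j\|^2)$. Since $1\le La_j\|s_j\|^2\le\kappa$, it is positive and the bound on $\gamma_j$ follows. Finally, $g_j$ is the sum of $-\alpha_j(w_j-Ap_j)$ and the error of one vector update. ∎

Thus computed step $j$ takes $(r_j,s_{j-1})$ to $(r_{j+1},s_j)$ by an $s$-kick, an exact step, and an $r$-kick.

### 2.2 The invariants

For $\sigma>0$, let $P=A(A+\sigma I)^{-1}$. Then $0\prec P\prec I$ and $(I-P)A=\sigma P$. Define

$$
X=r^T(I-P)r,\qquad Y=s^TPs,\qquad W=r^TPs,\qquad
H_\sigma=\sqrt{(W+\tfrac12)^2+XY}.
$$

**Lemma 2.** *An exact step preserves $H_\sigma$ and satisfies $XY'\le H_\sigma^2$. A kick of size $\eta$ changes $\theta$ by at most $\eta$ and $H_\sigma$ by at most $2\eta$.*

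*Proof.* Put $\nu=1/\|r\|^2$, $w=W+\frac12$, and $w_1=r^TPs'-\frac12$. Since $r^TPr=1/\nu-X$,

$$
w_1=w-\nu X,\qquad Y'=Y+2\nu w-\nu^2X.
$$

Hence $w_1^2+XY'=w^2+XY$. Since $s'^TAPs'=1/a-\sigma Y'$,

$$
W'+\tfrac12=w_1+a\sigma Y',\qquad X'=X-2a\sigma w_1-a^2\sigma^2Y'.
$$

Hence $(W'+\frac12)^2+X'Y'=w_1^2+XY'$. This proves the claims about exact steps.

The bound on the change in $\theta$ is immediate. As $H_\sigma$ is the length of $(W+\frac12,\sqrt X\sqrt Y)$, it suffices to show that each coordinate changes by at most $\eta$. For the terms $d$ and $g$, use Cauchy–Schwarz and the triangle inequality for the norms $\sqrt X$ and $\sqrt Y$. For the term $\gamma aAs$, where $a=1/\|s\|_A^2$, use

$$
a\,s^TAPs\le1,\qquad
Y\|aAs\|_{I-P}^2=(a\sigma Y)(a\,s^TAPs)\le1.
$$

Here $\sigma Y=s^T(I-P)As\le1/a$. ∎

Call a state *good* if it is reached from $(b,0)$ by exact steps and kicks of total size at most $1/20$. The initial state has $\theta=0$ and $H_\sigma=1/2$. Hence every good state satisfies

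$$
|\theta|\le1/20,\qquad 0.4\le H_\sigma\le0.6\quad\text{for all }\sigma>0.\tag{5}
$$

For $\sigma=\mu$ we have $X\ge\mu E/2$ and $Y\ge\|s\|^2/2$. For $\sigma=L$ we have $X\ge\|r\|^2/2$ and $Y\ge\|s\|_A^2/(2L)$. A good state therefore satisfies

$$
\mu E\|s\|^2\le2,\qquad \|r\|^2\|s\|_A^2\le2L.\tag{6}
$$

By Lemma 2, (6) also holds with $s'$ in place of $s$ and the same $r$. The first inequality is a perturbation-stable form of an error bound of Meurant and Tichý [12].

### 2.3 Total size of the kicks

Put

$$
\omega_j=a_j/E_j,\qquad \eta_j=\delta+\varepsilon\kappa\omega_j,\qquad S_j=\sum_{i\le j}\|r_i\|^{-2}.
$$

The number $\omega_j$ is essentially the relative decrease of $E$ in step $j$. The next lemma charges the rounding errors of each step to the progress it makes.

**Lemma 3.** *Under the hypotheses of Theorem 1, no breakdown occurs and all states of the run are good, including those partway through a kick. For $j<K$:*

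1. *Both kicks in step $j$ have size $O(\eta_j)$. Moreover, $\omega_j\le2$, $\sum_{j<K}\omega_j\lesssim\log(1/\tau)$, and $\sum_{j<K}\eta_j\lesssim\Delta$.*
2. *$\|s_{j-1}\|+1/\|r_j\|\lesssim\|s_j\|$ and $\|g_j\|\lesssim\varepsilon La_j\|s_j\|$.*
3. *The $r$-kick changes $E$ by $O(\varepsilon\kappa a_j)$, and $E_j-E_{j+1}=(1+O(\Delta))a_j$.*
4. *$\sqrt{S_j}\le2\|s_j\|$.*

*Proof.* Assume inductively that the kicks before step $j$ total at most $1/40$.

By (6), $\|r_j\|\|s_{j-1}\|\le\sqrt{2\kappa}$. Lemma 1 shows that the $s$-kick has size $O(\delta+\varepsilon\kappa)=O(\Delta)$, so the resulting state is good. In particular $r_j^Ts_j=1+\theta\ge0.95$, and $s_j\ne0$. Likewise $\|r_j\|\|s_j\|\le\sqrt{2\kappa}$, and the $r$-kick has size $O(\varepsilon\kappa)$. Thus all states in step $j$ are good.

Now (6), applied to $r_j$ and $s_j$, gives

$$
1\lesssim\|r_j\|\|s_j\|\lesssim\|r_j\|^2\|s_j\|^2\le2La_j\|s_j\|^2\le4\kappa\omega_j.
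$$

Also $\|s_{j-1}\|\le\|s_j\|+2/\|r_j\|$. With Lemma 1, these prove item 2 and the bound $O(\eta_j)$ on both kicks.

By (4), the exact step lowers $E$ by $(1+2\theta)a_j$, so $\omega_j\le2$. The $\gamma_j$ part of the $r$-kick changes $E$ by $(\gamma_j^2-2\gamma_j\theta)a_j$. For the other part, item 2 and (6) give

$$
\|g_j\|_{A^{-1}}\lesssim\varepsilon La_j\|s_j\|/\sqrt\mu\lesssim\varepsilon\kappa a_j/\sqrt{E_j}.
$$

So the $r$-kick changes $E$ by $O(\varepsilon\kappa a_j)$, and

$$
E_j-E_{j+1}=(1+2\theta+O(\varepsilon\kappa))a_j\ge\omega_jE_j/2.
$$

The same holds for all earlier steps. Since $E_j>\tau^2E_0$,

$$
\sum_{i\le j}\omega_i\le2+2\log(E_0/E_j)\lesssim\log(1/\tau).
$$

Hence the kicks through step $j$ total $O(\Delta)$, which is at most $1/40$ for small $c_*$. This closes the induction. It also gives $\theta=O(\Delta)$, completing items 1 and 3.

For item 4, put $T_j=\sum_{i\le j}\|d_i\|$. Since $1/\|r_i\|\le\sqrt{S_j}$, we have $T_j\le\sqrt{S_j}/20$. By (4),

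$$
(\|s_j\|+T_j)^2\ge(\|s_{j-1}+d_j\|+T_j)^2+\frac{0.9}{\|r_j\|^2}
\ge(\|s_{j-1}\|+T_{j-1})^2+\frac{0.9}{\|r_j\|^2}.
$$

Thus $\|s_j\|\ge(\sqrt{0.9}-1/20)\sqrt{S_j}$. ∎

## 3. The exact model

Let $\mathcal H_j$ be the Hilbert space of square-summable sequences $\phi=(\phi_m)_{m\ge0}$ with $\phi_m\in\mathbb R$ for $m<j$ and $\phi_m\in\mathbb R^n$ for $m\ge j$. Given a state $(r,s)$, set

$$
c_m=\begin{cases}\|r_m\|\phi_m,&m<j,\\ r^T\phi_m,&m\ge j,\end{cases}
\qquad D_m=c_m-c_{m+1}.
$$

Define a bounded positive semidefinite operator $\mathcal A_j[r,s]$ on $\mathcal H_j$ by

$$
\langle\phi,\mathcal A_j[r,s]\phi\rangle=\sum_{m<j}\frac{D_m^2}{a_m}+\sum_{m\ge j}\|\phi_m+D_ms\|_A^2.\tag{7}
$$

The first sum records the computed history. The second couples copies of $A$ through the current state. In particular, $\mathcal A_0[b,0]=A\oplus A\oplus\cdots$.

### 3.1 Exact steps are orthogonal similarities

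**Lemma 4.** *If an exact step takes $(r_j,s)$ to $(r',s_j)$, then $\mathcal A_j[r_j,s]$ and $\mathcal A_{j+1}[r',s_j]$ are orthogonally equivalent.*

*Proof.* For $m\ge j$, write $\phi_m=\psi_m+c_mr_j/\|r_j\|^2$ with $\psi_m\perp r_j$. Define $\phi'=U\phi$ by keeping the entries with $m<j$ and setting

$$
\phi'_j=c_j/\|r_j\|,\qquad \phi'_{m+1}=\psi_m+c_{m+1}r_j/\|r_j\|^2\quad(m\ge j).\tag{8}
$$

This only rearranges orthogonal components, so $U:\mathcal H_j\to\mathcal H_{j+1}$ is a bijective isometry.

For $m>j$, put $t_m=a_js_j^TA\phi'_m$ and $N_m=\|\phi'_m-t_ms_j\|_A^2$. For every real $t$,

$$
\|\phi'_m+ts_j\|_A^2=N_m+(t_m+t)^2/a_j.\tag{9}
$$

The coefficients of $\phi'$ for the new state are $c'_m=c_m$ for $m\le j$, and $c'_m=c_m-t_m$ for $m>j$. So the terms with $m<j$ in the two quadratic forms agree.

For $m\ge j$ we have $\phi_m+D_ms=\phi'_{m+1}+D_ms_j$. By (9), the rest of the old form equals

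$$
\sum_{m>j}N_m+\frac1{a_j}\sum_{m\ge j}(c_m-c'_{m+1})^2.
$$

The rest of the new form is

$$
\frac{(c_j-c'_{j+1})^2}{a_j}+\sum_{m>j}\Big(N_m+\frac{(t_m+c'_m-c'_{m+1})^2}{a_j}\Big).
$$

These are equal because $t_m+c'_m=c_m$. ∎

### 3.2 Kicks change the resolvents little

**Lemma 5.** *Consider the $s$-kick in step $j$ or the $r$-kick in step $j-1$ of the run, and let $\eta$ be its size. For every $\sigma>0$, it changes $\sigma(\mathcal A_j[r,s]+\sigma I)^{-1}$ by at most $52\eta$ in norm.*

*Proof.* Replace $A$ by $A/\sigma$ and each $a_m$ by $\sigma a_m$. This leaves the states and kick sizes unchanged, so we may assume $\sigma=1$.

Perform the kick linearly over a unit time interval. All intermediate states are good. Write $\mathcal A=\mathcal A_j[r,s]$, and use dots for time derivatives. The derivative of $(\mathcal A+I)^{-1}$ is $-(\mathcal A+I)^{-1}\dot{\mathcal A}(\mathcal A+I)^{-1}$. It therefore suffices to prove

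$$
\tfrac12|\langle\phi,\dot{\mathcal A}\phi\rangle|\le26\eta
\quad\text{for }\phi=(\mathcal A+I)^{-1}f,\ \|f\|=1.
$$

Each of $\|\phi\|$, $\|\mathcal A\phi\|$, and $\langle\phi,\mathcal A\phi\rangle$ is at most 1.

*Step 1: formulas.* For $m\ge j$, put $v_m=\phi_m+D_ms$ and $\pi_m=s^TAv_m$. For $0\le m<j$, put $\pi_m=D_m/a_m$. Set $\pi_{-1}=0$ and $G_m=\pi_m-\pi_{m-1}$. Summation by parts in (7) gives

$$
(\mathcal A\phi)_m=\|r_m\|G_m\quad(m<j),\qquad
(\mathcal A\phi)_m=Av_m+G_mr\quad(m\ge j),\tag{10}
$$

$$
\tfrac12\langle\phi,\dot{\mathcal A}\phi\rangle
=\sum_{m\ge j}\big(D_m\,\dot s^TAv_m+G_m\,\dot r^T\phi_m\big).\tag{11}
$$

Below, $c,D,\pi,G$ and $\pi^-=(\pi_{m-1})$ are sequences indexed by $m\ge j$, with the $\ell^2$ norm. Thus $\|D\|\le2\|c\|$, $\|\pi\|\le\|\pi^-\|$, and $\|G\|\le2\|\pi^-\|$.

*Step 2: $\|D\|\|G\|\le24$.* Take the $P$-norm of $D_ms=v_m-\phi_m$ and the $(I-P)$-norm of $G_mr=(\mathcal A\phi)_m-Av_m$. Both $\|v_m\|_P$ and $\|Av_m\|_{I-P}$ are at most $\|v_m\|_A$, and $\sum\|v_m\|_A^2\le1$. Hence

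$$
\sqrt Y\,\|D\|\le2,\qquad \sqrt X\,\|G\|\le2.\tag{12}
$$

By (10),

$$
(A+I)\phi_m=f_m-G_mr-D_mAs,\qquad (A+I)v_m=f_m-G_mr+D_ms.
$$

Multiply the first equation by $r^T(I-P)$ and the second by $s^TP$, noting that $I-P=(A+I)^{-1}$:

$$
c_m+WD_m=r^T(I-P)f_m-XG_m,\qquad \pi_m+WG_m=s^TPf_m+YD_m.
$$

With (12), these imply

$$
\|c+WD\|\le3\sqrt X,\qquad \|\pi^-+(1+W)G\|\le3\sqrt Y.
$$

By (5), $|W+\frac12|\le0.6$. So one of three cases holds.

- If $|W|\le\frac14$, then $\|c\|\le6\sqrt X$, so $\|D\|\le12\sqrt X$.
- If $|1+W|\le\frac14$, then $\|\pi^-\|\le6\sqrt Y$, so $\|G\|\le12\sqrt Y$.
- If $|W+\frac12|\le\frac14$, then $H_1\ge0.4$ gives $XY\ge1/16$.

In each case (12) gives $\|D\|\|G\|\le24$.

*Step 3: the $s$-kick.* Here $\dot s=d$ and $\dot r=0$. Substitute $Av_m=(\mathcal A\phi)_m-G_mr$ in (11). Since $\|D\|\le2\|r\|$, its absolute value is at most

$$
\|d\|\|D\|(1+\|r\|\|G\|)\le26\|r\|\|d\|.
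$$

*Step 4: the $r$-kick.* Here $s=s_{j-1}$ is fixed and $\dot r=g-\gamma aAs$, with $a=a_{j-1}$. By (10) and Lemma 3(4),

$$
|\pi_{j-1}|=\Big|\sum_{m<j}\frac{(\mathcal A\phi)_m}{\|r_m\|}\Big|\le\sqrt{S_{j-1}}\le2\|s\|.
$$

For $m\ge j$ we have $s^T(\mathcal A\phi)_m=\pi_m+\theta G_m$, so $\|\pi\|\le\|s\|+\|G\|/20$. As $\|G\|\le2\|\pi\|+|\pi_{j-1}|$, it follows that $\|G\|\le5\|s\|$. Hence $g$ contributes at most $5\|g\|\|s\|$ to (11).

For the other term, $a\,s^TA\phi_m=a\pi_m-D_m$. Also $a\pi_m^2\le\|v_m\|_A^2$ for $m\ge j$, and $a\pi_{j-1}^2=D_{j-1}^2/a$. Thus $a\|\pi^-\|^2\le\langle\phi,\mathcal A\phi\rangle\le1$. The contribution is at most

$$
|\gamma|\,(a\|G\|\|\pi\|+\|G\|\|D\|)\le26|\gamma|.\qquad∎
$$

### 3.3 Proof of Theorem 1

Lemma 3 gives absence of breakdown and monotonicity. Let $\mathcal A=\mathcal A_K[r_K,s_{K-1}]$.

*Spectrum.* Apply Lemmas 4 and 5 along the run, and sum the kick sizes by Lemma 3. We obtain an operator $\mathcal B$, orthogonally equivalent to $A\oplus A\oplus\cdots$, with

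$$
\|\sigma(\mathcal A+\sigma I)^{-1}-\sigma(\mathcal B+\sigma I)^{-1}\|\lesssim\Delta
\quad\text{for all }\sigma>0.
$$

Let $\lambda\ge0$ be in the spectrum of $\mathcal A$. By self-adjointness, $\sigma/(\lambda+\sigma)$ lies within $O(\Delta)$ of some $\sigma/(\lambda_i+\sigma)$. Taking $\sigma=\mu$ excludes $\lambda=0$. Taking $\sigma=\lambda$ then gives $|\lambda-\lambda_i|\lesssim\Delta(\lambda+\lambda_i)$. Hence $\lambda\in\Sigma(C\Delta)$.

*Residuals.* For $m\le K$, let $\tilde r_m\in\mathcal H_K$ represent the functional $\phi\mapsto c_m$. These vectors are orthogonal, and $\|\tilde r_m\|=\|r_m\|$.

For $i<K$, put $\tilde s_i=\sum_{m\le i}\tilde r_m/\|r_m\|^2$. Its entries with $m\ge K$ vanish, and its only nonzero difference is $D_i=1$. By (7),

$$
\mathcal A\tilde s_i=(\tilde r_i-\tilde r_{i+1})/a_i,\qquad
\langle\tilde s_i,\mathcal A\tilde s_i\rangle=1/a_i.
$$

These are the relations (3). So the $\tilde r_m$ are the exact CG residuals for $(\mathcal A,\tilde r_0)$.

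*Energies.* Put $\tilde E_m=\langle\tilde r_m,\mathcal A^{-1}\tilde r_m\rangle$ and $\theta=r_K^Ts_{K-1}$. We claim that

$$
\tilde E_K=E_K/(1+2\theta).\tag{13}
$$

This is trivial if $r_K=0$. Otherwise, use $\tilde E_K=\sup_{\phi\ne0}c_K^2/\langle\phi,\mathcal A\phi\rangle$. Cauchy–Schwarz and telescoping give

$$
E_K\langle\phi,\mathcal A\phi\rangle\ge\sum_{m\ge K}(c_m+\theta D_m)^2
=(1+2\theta)c_K^2+\sum_{m\ge K}\big(\theta c_m-(1+\theta)c_{m+1}\big)^2.
$$

This proves "$\le$" in (13). For equality, take $c_m=1$ for $m<K$. For $m\ge K$, take

$$
c_m=\Big(\frac\theta{1+\theta}\Big)^{m-K},\qquad
\phi_m=(c_m+\theta D_m)\frac{A^{-1}r_K}{E_K}-D_ms_{K-1}.
$$

This is consistent with $c_m=r_K^T\phi_m$, and it gives $E_K\langle\phi,\mathcal A\phi\rangle=1+2\theta$.

By (4), exact CG has $\tilde E_j-\tilde E_{j+1}=a_j$. Combining this with (13) and Lemma 3(3) gives $\tilde E_j=(1+O(\Delta))E_j$ for all $j\le K$.

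*Finite dimension.* The numbers $\|\tilde r_j\|$ and $\tilde E_j$ for $j\le K$ depend only on the moments of orders $-1,\dots,2K$ of the spectral measure of $(\mathcal A,\tilde r_0)$. By Carathéodory's theorem, a finitely supported measure on the same compact spectrum has the same moments. Its nodes define $\tilde A$, and the square roots of its weights define $\tilde b$.

Finally, (2) follows from the optimality property of exact CG. ∎

### 3.4 Proof of Theorem 2

Apply Theorem 1 with $k=\lceil\sqrt\kappa\log(2/\tau)\rceil$, for which $\Delta\lesssim\Delta_\tau$. Chebyshev polynomials in (2) give

$$
\sqrt{E_j/E_0}\le2(1+C\Delta_\tau)\exp\Big(-\frac{2j}{(1+C\Delta_\tau)\sqrt\kappa}\Big)\qquad(j\le K).
$$

After enlarging the constant, the right side is at most $\tau$ at the index stated in Theorem 2. That index is at most $k$ when $c_*$ is small. So the tolerance is met by that index. ∎

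## 4. Stability

We first bound the Euclidean size of the iterates. The proof uses a perturbation-stable form of the monotonicity of the Euclidean error, due to Hestenes and Stiefel [10].

**Lemma 6.** *Under the hypotheses of Theorem 1, in the variables of §2, we have $\|A^{-1}r_j\|\lesssim\|x\|$ for $j\le K$. For $j<K$,*

$$
\|\alpha_jp_j\|\lesssim\omega_j\|x\|,\qquad
\|A^{-1}g_j\|\lesssim\varepsilon\kappa\omega_j\|x\|.
$$

*Proof.* For a good state, put $e=A^{-1}r$, $\hat E=E/(1+2\theta)$, and

$$
\Phi^2=\|e-\hat Es\|^2+\|\hat Es\|^2.
$$

Initially $\Phi=\|x\|$, and always $\|e\|\le\sqrt2\,\Phi$.

An exact step has $e'=e-as'$ and $\hat E'=\hat E-a$. Therefore

$$
e'-\hat E's'=(e-\hat Es)-\hat Er/\|r\|^2.
$$

Using $r^T(e-\hat Es)=(1+\theta)\hat E$ and (4), we obtain

$$
\|e'-\hat E's'\|^2+\hat E^2\|s'\|^2=\Phi^2.
$$

Thus $\Phi'\le\Phi$ and $\hat E\|s'\|\le\Phi$. If $\Phi_j^+$ is the value just before the exact part of step $j$, then $E_j\|s_j\|\lesssim\Phi_j^+$.

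By Lemma 3, the kicks in step $j$ change $\theta$ by $O(\eta_j)$, $s$ by $O(\eta_j\|s_j\|)$, and $E$ by $O(\eta_jE_j)$. They change $e$ by at most

$$
|\gamma_j|a_j\|s_j\|+\|g_j\|/\mu\lesssim\varepsilon\kappa a_j\|s_j\|\le\eta_jE_j\|s_j\|.
$$

So each kick changes $\Phi$ by $O(\eta_jE_j\|s_j\|)=O(\eta_j\Phi_j^+)$. Step $j$ therefore multiplies $\Phi$ by at most $1+C\eta_j$, and $\Phi\lesssim\|x\|$ throughout.

Finally, $a_j\|s_j\|=\omega_jE_j\|s_j\|\lesssim\omega_j\|x\|$. This gives the last two bounds. ∎

### Proof of Theorem 3

Return to the original variables, in which Lemma 6 holds in the $M$-norm.

**(a)** We have $\kappa(A)\le\kappa\,\kappa(M)\le1/u$. With $\tau=u^{3/2}$, the inequality $E_j\le\tau^2E_0$ therefore implies $\|r_j\|\le u\|b\|$. Theorem 2 gives $k\lesssim\sqrt\kappa\,\ell$. Lemmas 3 and 6 apply to these $k$ steps, and $\sum_{j<k}\omega_j\lesssim\ell$.

Write $x_{j+1}=x_j+\alpha_jp_j+h_j$. The local errors satisfy

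$$
\|h_j\|\lesssim u(\|x_j\|+\|\alpha_jp_j\|),\qquad
\|g_j\|\lesssim u\|r_j\|+\varepsilon_0\|A\|\|\alpha_jp_j\|.\tag{14}
$$

As in [7], the two updates give

$$
x-x_j=A^{-1}r_j-\sum_{i<j}(A^{-1}g_i+h_i).\tag{15}
$$

By Lemma 6,

$$
\sum_{i<k}\|A^{-1}g_i\|_M\lesssim\varepsilon\kappa\ell\|x\|_M,\qquad
\|h_i\|_M\lesssim\varepsilon(\|x_i\|_M+\|x\|_M).
$$

Since $k\varepsilon\lesssim\varepsilon\kappa\ell$ is small, (15) gives $\max_{j\le k}\|x_j\|_M\lesssim\|x\|_M$. The stopping test gives

$$
\|A^{-1}r_k\|_M\le u\,\kappa(M)^{1/2}\|b\|_{M^{-1}}/\mu\le\varepsilon\kappa\|x\|_M.
$$

The forward error bound now follows from (15).

Put $N=\|M^{-1}\|^{1/2}\|x\|_M$. We have shown that $\|x_j\|\lesssim N$, $\|r_j\|\lesssim\|A\|N$, and $\sum_j\|\alpha_jp_j\|\lesssim\ell N$. Multiplying (15) by $A$ and using (14) gives

$$
\|b-Ax_k\|\lesssim(ku+\varepsilon_0\ell)\|A\|N.\tag{16}
$$

Since $N\le\kappa(M)^{1/2}\|x\|$, this proves the residual bound.

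For $M=I$, the forward bound gives $\|x_k\|\ge\|x\|/2$. Take $F=(b-Ax_k)x_k^T/\|x_k\|^2$.

**(b)** We also have

$$
\|A\|N\le\|A\|\|M^{-1}\|\|b\|/\mu\le\kappa\,\kappa(M)\|b\|.
$$

By (16), for any right-hand side $\hat t$ the solver returns $d$ with $\|\hat t-Ad\|\lesssim\vartheta\|\hat t\|$. (For $\hat t=0$ it returns $d=0$.)

Let $y_i$ be the current refinement iterate and $t_i=b-Ay_i$. The computed residual $\hat t_i$ has error $O(u\|t_i\|+\varepsilon_0\|A\|\|y_i\|)$. Forming $y_i+d$ has error at most $u(\|y_i\|+\|d\|)$. Now use

$$
\|y_i\|\le\|x\|+\|A^{-1}\|\|t_i\|,\qquad
\|d\|\lesssim\|A^{-1}\|\|\hat t_i\|,\qquad
\varepsilon_0\kappa(A)\le\vartheta.
$$

These give

$$
\|t_{i+1}\|\le C\vartheta\|t_i\|+C\varepsilon_0\|A\|\|x\|.
$$

For small $c_*$ we have $C\vartheta\le\sqrt\vartheta\le1/2$. After the stated number of solves, $\|b-Ay\|\lesssim\varepsilon_0\|A\|\|x\|$. Hence $\|x-y\|\lesssim\vartheta\|x\|$, so $\|x\|\le2\|y\|$. ∎

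## 5. Sharpness: proof of Theorem 4

Both parts use Euler's product in the form

$$
\prod_{j\ge1}\Big(1+\frac1{j^2t^2}\Big)=\frac{\sinh(\pi/t)}{\pi/t}\le e^{\pi/t}\qquad(t>0).\tag{17}
$$

**(a)** Let

$$
J=\begin{pmatrix}0&1&-1\\-1&0&1\\1&-1&0\end{pmatrix}.
$$

In each matrix–vector product, give the multiplication by the entry $A_{lm}$ the relative error $uJ_{lm}$. Perform all other operations exactly. The computed product is $(A+u\frac{\kappa-1}3J)p$.

On the plane $\mathbf 1^\perp$, the matrix $A$ is the identity and $J/\sqrt3$ is a quarter turn. All iterates stay in this plane. Identify it with $\mathbb C$, so that $w_j=(1+i\gamma)p_j$. Then (1) becomes

$$
s_j=s_{j-1}+r_j/|r_j|^2,\qquad r_{j+1}=r_j-(1+i\gamma)s_j/|s_j|^2.
$$

By induction, $r_j\bar s_j=1-ij\gamma$ and $r_{j+1}\bar s_j=-i(j+1)\gamma$. Multiplying the squared moduli of the ratios gives

$$
\frac{|r_k|^2}{|b|^2}=(1+k^2\gamma^2)\prod_{j=1}^k\Big(1+\frac1{j^2\gamma^2}\Big)^{-1}.
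$$

Now apply (17).

**(b)** Pair orthonormal eigenvectors with equal eigenvalues. This identifies $A$ with a positive diagonal matrix on $\mathbb C^{n/2}$. Choose $z_j=(1+i\delta)r_j$. Then $\rho_j=\|r_j\|^2$ and

$$
s_j=s_{j-1}+(1+i\delta)r_j/\|r_j\|^2,\qquad r_{j+1}=r_j-a_jAs_j.
$$

By induction, $r_j^*s_j=1+i(j+1)\delta$. Hence $E_{j+1}=E_j-a_j$, and Cauchy–Schwarz gives $E_j/a_j\ge1+(j+1)^2\delta^2$. Thus

$$
E_j/E_{j-1}\ge\big(1+1/(j\delta)^2\big)^{-1},\tag{18}
$$

and (17) proves the first claim.

For the second, take $A=I$ and $k\delta$ small. Choose $\tau$ so small that $K=k$, and then let $u\to0$. Exact CG with spectrum in $[1-t,1+t]$ has $\tilde E_k\le t^2\tilde E_{k-1}$. Comparison with (18) forces $t\gtrsim k\delta$. ∎

## 6. Lanczos: proof of Theorem 5

On $\mathcal H_j$, now put $c_m=\phi_m$ for $m<j$ and $c_m=q_j^T\phi_m$ for $m\ge j$. Define

$$
Q_j(\phi)=\sum_{m<j}(\alpha_mc_m^2+2\beta_{m+1}c_mc_{m+1})
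+\sum_{m\ge j}\big(\phi_m^TA\phi_m-2(c_m-c_{m+1})\beta_jq_{j-1}^T\phi_m\big).
$$

Then $Q_0$ is the quadratic form of $A\oplus A\oplus\cdots$.

Fix $j<k$. Put $y=\beta_jq_{j-1}$ and $y'=\beta_{j+1}q_{j+1}$, and use the isometry $U$ of (8) with $q_j$ in place of $r_j$. Thus

$$
\phi_m=\psi_m+c_mq_j,\qquad (U\phi)_j=c_j,\qquad (U\phi)_{m+1}=\psi_m+c_{m+1}q_j\quad(m\ge j).
$$

By hypothesis, $q_j^Ty$, $q_j^Ty'$, and $q_j^TAq_j-\alpha_j$ are $O(\eta)$. Also

$$
\psi_m^TAq_j=\psi_m^T(y+y')+O(\eta\|\psi_m\|).
$$

The terms with $m<j$ in $Q_j(\phi)$ and $Q_{j+1}(U\phi)$ agree. Up to $O(\eta\|\phi\|^2)$, the remaining terms of $Q_j(\phi)$ sum to

$$
\sum_{m\ge j}\big(\psi_m^TA\psi_m+\alpha_jc_m^2+2c_my'^T\psi_m+2c_{m+1}y^T\psi_m\big).
$$

To the same accuracy, those of $Q_{j+1}(U\phi)$ sum to

$$
\begin{aligned}
\alpha_jc_j^2+2c_jy'^T\psi_j+\sum_{m\ge j}\big(&\psi_m^TA\psi_m+\alpha_jc_{m+1}^2+2c_{m+1}(y+y')^T\psi_m\\
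&-2c_{m+1}y'^T(\psi_m-\psi_{m+1})\big).
\end{aligned}
$$

The two displayed expressions are equal. Summing the errors over $j$ shows that the operator of $Q_k$ is within $Ck\eta$ in norm of an orthogonal copy of $A\oplus A\oplus\cdots$.

By the definition of $Q_k$, the orthonormal vectors representing $c_0,\dots,c_k$ satisfy the exact Lanczos recurrence with the given coefficients. Matching the moments of orders $0,\dots,2k$, as in §3.3, gives a finite matrix.

For optimality, take $A=I$ on $\mathbb R^2=\mathbb C$, with $q_j=i^j$, $\alpha_j=1$, and $\beta_j=j\eta$. The hypotheses hold. Any matrix $\tilde A$ producing these coefficients exactly satisfies $\|\tilde A-I\|\ge\beta_k=k\eta$. ∎

## References

1. N. Amsel et al., *Linear systems and eigenvalue problems: open questions from a Simons workshop*, arXiv:2602.05394.
2. T. Bake, E. Carson, Y. Ma, *Forward and backward error bounds for a mixed precision preconditioned conjugate gradient algorithm*, arXiv:2510.11379.
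3. J. A. M. Bollen, *Numerical stability of descent methods for solving linear equations*, Numer. Math. 43 (1984).
4. T. Chen, *A simple stability analysis of the Lanczos algorithm in finite precision arithmetic*, arXiv:2608.21268.
5. E. N. Epperly, A. Greenbaum, Y. Nakatsukasa, *Stable algorithms for general linear systems by preconditioning the normal equations*, arXiv:2502.17767.
6. E. N. Epperly, *Make the most of what you have: resource-efficient randomized algorithms for matrix computations*, arXiv:2512.15929.
7. A. Greenbaum, *Estimating the attainable accuracy of recursively computed residual methods*, SIAM J. Matrix Anal. Appl. 18 (1997).
8. A. Greenbaum, *Behavior of slightly perturbed Lanczos and conjugate-gradient recurrences*, Linear Algebra Appl. 113 (1989).
9. G. H. Golub, Q. Ye, *Inexact preconditioned conjugate gradient method with inner-outer iteration*, SIAM J. Sci. Comput. 21 (1999).
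10. M. R. Hestenes, E. Stiefel, *Methods of conjugate gradients for solving linear systems*, J. Res. Nat. Bur. Standards 49 (1952).
11. A. V. Knyazev, *Repeated Lanczos eigenvectors as reflections in Plato's cave*, arXiv:2612.00429.
12. G. Meurant, P. Tichý, *Approximating the extreme Ritz values and upper bounds for the A-norm of the error in CG*, Numer. Algorithms 82 (2019).
13. J. Moser, A. P. Veselov, *Discrete versions of some classical integrable systems and factorization of matrix polynomials*, Comm. Math. Phys. 139 (1991).
14. C. Musco, C. Musco, A. Sidford, *Stability of the Lanczos method for matrix function approximation*, SODA 2018.
15. Y. Notay, *Flexible conjugate gradients*, SIAM J. Sci. Comput. 22 (2000).
16. C. C. Paige, *Error analysis of the Lanczos algorithm for tridiagonalizing a symmetric matrix*, J. Inst. Math. Appl. 18 (1976).
17. C. C. Paige, *Accuracy and effectiveness of the Lanczos algorithm for the symmetric eigenproblem*, Linear Algebra Appl. 34 (1980).
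18. M. Sinha, *Finite-precision symmetric Krylov methods: exact rounding examples, block Paige identities, and a variable-block Lanczos model*, arXiv:2609.08066.
19. H. Woźniakowski, *Roundoff-error analysis of a new class of conjugate-gradient algorithms*, Linear Algebra Appl. 29 (1980).
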